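\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{times,amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sy}{\mathfrak{S}}
\DeclareMathOperator{\Ch}{Ch}

\title{On uniform bounds for Jack characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent{\bf Abstract.}
We prove that the normalized Jack character of a Young diagram with $n$ boxes, evaluated on a permutation $\sigma$, is at most $(121\,s/n)^{|\sigma|}$ in absolute value. Here $s$ is the larger of the width and the height of the anisotropic diagram, and $|\sigma|$ is the least number of transpositions needed to write $\sigma$. There is no restriction on the diagram, the permutation or the Jack parameter $\alpha>0$. For $\alpha=1$, this proves a conjecture of Moore and Russell on characters of symmetric groups.

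We then show that generating polynomials of products of Jack characters have no zeros near the origin. As a consequence, the Kronecker coefficient of three diagrams is positive as soon as $s_1s_2s_3\le cn^2$, a condition which is optimal up to the constant $c$. For balanced diagrams, we obtain an asymptotic formula for this coefficient and for its Jack analogue.

\medskip\noindent{\bf R\'esum\'e.}
Nous majorons le caract\`ere de Jack normalis\'e d'un diagramme \`a $n$ cases par $(121\,s/n)^{|\sigma|}$, sans restriction sur le diagramme, la permutation $\sigma$ ou le param\`etre $\alpha>0$. Pour $\alpha=1$, cela d\'emontre une conjecture de Moore et Russell. Nous en tirons un crit\`ere de positivit\'e des coefficients de Kronecker, optimal \`a une constante pr\`es, ainsi qu'un \'equivalent de ces coefficients pour les diagrammes \'equilibr\'es.
\end{abstract}

\section{Introduction}

\subsection{Size of Jack characters}
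Let $\lambda$ be a Young diagram with $n$ boxes and let $\alpha>0$. The expansion of the Jack polynomial $J^{(\alpha)}_\lambda$ in power sums defines a class function $\chi_\lambda=\chi_\lambda^{(\alpha)}$ on the symmetric group:
\begin{equation}\label{EqDef}
J^{(\alpha)}_\lambda=\sum_{\sigma\in\Sy_n}\alpha^{|\sigma|/2}\,\chi_\lambda(\sigma)\,p_\sigma .
\end{equation}
Here $p_\sigma$ is the power sum indexed by the cycle type of $\sigma$, and $|\sigma|$ is $n$ minus the number of cycles. We call $\chi_\lambda$ the \emph{normalized Jack character}. For $\alpha=1$, it is the irreducible character of $\Sy_n$ divided by its degree $f^\lambda$. We set
\[ s(\lambda)=\max\big(\sqrt\alpha\,\lambda_1,\ \lambda'_1/\sqrt\alpha\big),\]
where $\lambda'$ is the conjugate diagram. One always has $s(\lambda)\ge\sqrt n$. Diagrams with $s(\lambda)\le A\sqrt n$, for a fixed $A$, are called \emph{balanced}.

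A main purpose of Kerov polynomials is to estimate these characters. The work of Biane \cite{Biane} for $\alpha=1$, and that of Lassalle \cite{Lassalle09} and of Do\l\k ega and F\'eray \cite{DF13,DF16} for general $\alpha$, show that $\chi_\lambda(\sigma)=O(n^{-|\sigma|/2})$ on balanced diagrams when $\sigma$ is \emph{fixed}. But many applications involve a sum over the whole group, and require a bound which is uniform in $\sigma$.

For $\alpha=1$, Moore and Russell \cite{MooreRussell} conjectured the uniform bound $(C/\sqrt n)^{|\sigma|}$; see also \cite{RattanSniady}. After results of Roichman \cite{Roichman} and of Rattan and \'Sniady \cite{RattanSniady}, F\'eray and \'Sniady \cite{FS} proved that
\begin{equation}\label{EqFS}
|\chi^{(1)}_\lambda(\sigma)|\le\Big[C\max\Big(\frac{s(\lambda)}n,\frac{|\sigma|}n\Big)\Big]^{|\sigma|}.
\end{equation}
This settles the conjecture for $|\sigma|=O(\sqrt n)$. For balanced diagrams, Teyssier and Th\'evenin \cite{TT} obtained the bound $(C/\sqrt{|\sigma|})^{|\sigma|}$, which settles it when $|\sigma|$ is of order $n$. We know of no proof in between: at $|\sigma|=n^{2/3}$, both results have $n^{-1/3}$ in place of $n^{-1/2}$. For general $\alpha$, the finest estimates that we know \cite{SniadyAsym,SniadyFact} concern fixed permutations.

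Our first result removes the term $|\sigma|/n$ from \eqref{EqFS}, for all values of $\alpha$ at once.

\begin{theorem}\label{ThmBound}
For every $\alpha>0$, every diagram $\lambda$ with $n$ boxes and every $\sigma\in\Sy_n$,
\[ |\chi_\lambda(\sigma)|\le\Big(121\,\frac{s(\lambda)}{n}\Big)^{|\sigma|}.\]
Moreover, if $k_1,\dots,k_\ell$ are the lengths of the non-trivial cycles of $\sigma$, then
\[ |\chi_\lambda(\sigma)|\le 121^{|\sigma|}\prod_{h=1}^{\ell}
\bigg(\alpha^{\frac{k_h-1}2}\sum_i\Big(\frac{\lambda_i}n\Big)^{k_h}
+\alpha^{-\frac{k_h-1}2}\sum_j\Big(\frac{\lambda'_j}n\Big)^{k_h}\bigg).\]
\end{theorem}

This theorem is proved in Section \ref{SubsectMain}. For $\alpha=1$, the last product is Thoma's formula for the characters of $\Sy_\infty$, with all signs made positive. That formula and its Jack analogue \cite{KOO} describe a limit in which $\sigma$ is fixed. Theorem \ref{ThmBound} turns them into an inequality valid for each $n$ and each $\sigma$.

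We have not optimized the constant. In particular, the theorem says nothing when a single row contains most of the boxes. Bounds in terms of $f^\lambda$, such as those of Larsen and Shalev \cite{LarsenShalev}, are better suited to that case.

\subsection{Colorings instead of maps}
The proof of \eqref{EqFS} writes a character as a signed sum over maps, and such a formula now exists for all $\alpha$ \cite{BDD}. When $|\sigma|$ exceeds $s(\lambda)$, there are too many maps of high genus to estimate this sum term by term.

We start instead from the formula of Knop and Sahi \cite{KnopSahi}, which is a sum over colorings of the boxes of $\lambda$. Haglund and Wilson \cite{HaglundWilson} related it to chromatic symmetric functions and deduced a power-sum expansion; our Proposition \ref{PropExpansion} is a variant of theirs. Our observation is that the underlying graph has weighted degrees of order $s(\lambda)$, and that its edges of positive weight form a forest. Penrose's identity \cite{Penrose} then cancels every term which is not a forest. This use of Penrose's identity follows Sokal's work \cite{Sokal} on the zeros of chromatic polynomials.

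\subsection{Applications}
The same expansion shows that the generating polynomial of a Jack character has no zeros in an explicit polydisc. We prove in Section \ref{SubsectProducts} that this property passes to \emph{products} of characters. This gives lower bounds for sums with many cancellations. The main example is the Kronecker coefficient $g(\lambda^1,\lambda^2,\lambda^3)$, that is, the multiplicity of the irreducible representation $V^{\lambda^3}$ in $V^{\lambda^1}\otimes V^{\lambda^2}$.

\begin{theorem}\label{ThmKron}
There is an absolute constant $c>0$ with the following property. Let $\lambda^1,\lambda^2,\lambda^3$ be diagrams with $n$ boxes, and let $s_i$ be the length of the longest row or column of $\lambda^i$. If $s_1s_2s_3\le c\,n^2$, then $g(\lambda^1,\lambda^2,\lambda^3)>0$ and
\[ g(\lambda^1,\lambda^2,\lambda^3)=\frac{f^{\lambda^1}f^{\lambda^2}f^{\lambda^3}}{n!}\,
\exp\Big(O\Big(\frac{s_1s_2s_3}{n}\Big)\Big),\]
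with an absolute implied constant. Under the same condition, $V^{\lambda^1}\otimes V^{\lambda^2}\otimes V^{\lambda^3}$ contains every irreducible representation of $\Sy_n$.
\end{theorem}

The statement is false for $c>1$ (Remark \ref{RmkOptimal}). Its hypothesis holds for all balanced triples when $n$ is large, and Theorem \ref{ThmEquiv} then gives an asymptotic equivalent of $g$. The positivity results of this kind that we know concern special shapes, mostly staircases, or random diagrams \cite{Ikenmeyer,LuoSellke,HarmanRyba}.

Both the positivity and the asymptotic formula extend to all $\alpha$. We also obtain a uniform version of \'Sniady's approximate factorization property \cite{SniadyFact}, and two-sided estimates for Jack binomial coefficients.

\medskip
{\em Outline of the paper.}
Section \ref{SectDef} fixes the notation and rewrites the Knop--Sahi formula. Theorem \ref{ThmBound} is proved in Section \ref{SectBound}. Section \ref{SectZeros} locates the zeros of generating polynomials, and Section \ref{SectAppl} contains the applications to large Young diagrams.

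\section{Jack characters and colorings}\label{SectDef}

\subsection{Partitions and permutations}
We follow Macdonald's book \cite{Macdonald} for symmetric functions. A partition $\mu$ has size $|\mu|$, length $\ell(\mu)$, and $\ell_k$ parts equal to $k$. We write
\[ z_\mu=\prod_k k^{\ell_k}\,\ell_k!,\qquad y_\mu=\prod_k y_k^{\ell_k},\qquad (n)_K=n(n-1)\cdots(n-K+1).\]
A partition is \emph{reduced} if it has no part equal to $1$. The \emph{reduced type} of a permutation lists the lengths of its non-trivial cycles. In $\Sy_n$ there are $(n)_{|\mu|}/z_\mu$ permutations of reduced type $\mu$, and they satisfy $|\sigma|=|\mu|-\ell(\mu)$. For a class function $f$, we denote by $f(\mu)$ its value on these permutations.

\subsection{Jack characters}
Let $\lambda\vdash n$. The function $\chi_\lambda$ is defined by \eqref{EqDef}, where $J^{(\alpha)}_\lambda$ is normalized as in \cite[VI, (10.22)]{Macdonald}. It is real and $\chi_\lambda(\mathrm{id})=1$. For a reduced partition $\mu$, we set
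\[ \Ch_\mu(\lambda)=(n)_{|\mu|}\,\chi_\lambda(\mu),\]
with the value $0$ if $|\mu|>n$. This is the Jack character of \cite{DF13}.

Let $j_\lambda^{(\alpha)}$ be the squared norm of $J^{(\alpha)}_\lambda$, and let $\PP_n(\lambda)=\alpha^n n!/j^{(\alpha)}_\lambda$ be the Jack--Plancherel measure. The orthogonality of Jack polynomials reads
\begin{equation}\label{EqOrth}
\sum_{\sigma\in\Sy_n}\chi_\lambda(\sigma)\chi_\nu(\sigma)=\frac{\delta_{\lambda,\nu}}{\PP_n(\lambda)}\qquad(\lambda,\nu\vdash n).
\end{equation}

\subsection{The graph of a Young diagram}
We define a simple weighted graph $G_\lambda$. Its vertices are the boxes $(i,j)$ of $\lambda$, where $i$ is the row and $j$ the column. It has two kinds of edges.
\begin{itemize}
\item A \emph{horizontal} edge joins $(i,j-1)$ to $(i,j)$. Its weight is $v_e=\alpha(\lambda_i-j+1)+\lambda'_j-i$.
\item An \emph{attacking} edge joins $(i,j)$ to each other box of column $j$, and to each box $(i',j-1)$ with $i'<i$. Its weight is $v_e=-1$.
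\end{itemize}
The horizontal edges form disjoint paths, one for each row.

\begin{theorem}[Knop and Sahi {\cite[Theorem 5.1]{KnopSahi}}]\label{ThmKS}
One has
\[ J^{(\alpha)}_\lambda=\sum_{T:\lambda\to\{1,2,\dots\}}\ \prod_{\substack{e=\{u,u'\}\\ T(u)=T(u')}}(1+v_e)\ \prod_{u\in\lambda}x_{T(u)},\]
where $e$ runs over the edges of $G_\lambda$.
\end{theorem}

In the original formulation, the factor $1+v_e=0$ of an attacking edge is the admissibility condition on $T$. The factor $1+v_e$ of a horizontal edge is the weight of a critical box.

For a box $u=(i,j)$, we put
\[ \Delta(u)=\frac1{\sqrt\alpha}\sum_{e\ni u}|v_e|,\qquad s(u)=\max\big(\sqrt\alpha\,\lambda_i,\ \lambda'_j/\sqrt\alpha\big)\le s(\lambda).\]
The box $u$ lies on at most $(\lambda'_j-1)+(i-1)+(\lambda'_j-i)\le2\lambda'_j$ attacking edges. It lies on at most two horizontal edges, each of weight at most $\alpha\lambda_i+\lambda'_j$. Hence
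\begin{equation}\label{EqDegree}
\Delta(u)\le 6\,s(u).
\end{equation}

\subsection{Expansion over disjoint sets of boxes}
For a non-empty set $B$ of boxes, define
\[ w(B)=\alpha^{-\frac{|B|-1}2}\sum_{A}\ \prod_{e\in A}v_e ,\]
where $A$ runs over the sets of edges of $G_\lambda$ inside $B$ such that the graph $(B,A)$ is connected. In particular, $w(B)=1$ if $|B|=1$.

\begin{proposition}\label{PropExpansion}
For every reduced partition $\mu$,
\[ \frac{\Ch_\mu(\lambda)}{z_\mu}=\sum_{\{B_1,\dots,B_\ell\}}w(B_1)\cdots w(B_\ell),\]
where the sum runs over unordered families of disjoint sets of boxes whose sizes are the parts of $\mu$.
\end{proposition}

\begin{proof}
Expand the product over edges in Theorem \ref{ThmKS}. We get a sum over sets $A$ of edges, with weight $\prod_{e\in A}v_e$, and over colorings $T$ which are constant on each connected component of $(\lambda,A)$. The colorings of a component $B$ contribute $p_{|B|}$. Grouping the sets $A$ according to their components gives
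\[ J^{(\alpha)}_\lambda=\sum_{\pi}\ \prod_{B\in\pi}\alpha^{\frac{|B|-1}2}\,w(B)\,p_{|B|},\]
where $\pi$ runs over the set partitions of the boxes. Now compare the coefficient of $p_\mu\,p_1^{n-|\mu|}$ with the one in \eqref{EqDef}.
\end{proof}

\section{Uniform bound}\label{SectBound}

\subsection{Cancellations}
Set $W(u,u')=|v_e|/\sqrt\alpha$ if $e=\{u,u'\}$ is an edge of $G_\lambda$, and $W(u,u')=0$ otherwise. This symmetric matrix has row sums $\Delta(u)$.

\begin{lemma}\label{LemPenrose}
For every non-empty set $B$ of boxes,
\[ |w(B)|\le\sum_{\tau}\ \prod_{\{u,u'\}\in\tau}W(u,u'),\]
where $\tau$ runs over the trees of $G_\lambda$ with vertex set $B$.
\end{lemma}

\begin{proof}
Order the edges so that the horizontal ones come first. Given $A$ with $(B,A)$ connected, scan its edges in this order, and keep an edge when it creates no cycle with those already kept. This produces a tree $\tau(A)$ on $B$.

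For a tree $\tau$ on $B$, let $X(\tau)$ be the set of edges $e\notin\tau$ inside $B$ which come later than all edges of the path of $\tau$ joining the ends of $e$. Then $\tau(A)=\tau$ if and only if $\tau\subseteq A\subseteq\tau\cup X(\tau)$. Therefore
\[ \sum_A\prod_{e\in A}v_e=\sum_\tau\ \prod_{e\in\tau}v_e\prod_{e\in X(\tau)}(1+v_e).\]
If $X(\tau)$ contained a horizontal edge, the corresponding path of $\tau$ would consist of horizontal edges too. We would get a cycle of horizontal edges, which is impossible. So all edges of $X(\tau)$ have weight $-1$, and the last product is $0$ or $1$. As $\tau$ has $|B|-1$ edges, the lemma follows.
\end{proof}

\subsection{Counting trees}
\begin{lemma}\label{LemTrees}
For $k\ge2$ and any box $u_0$, one has
\[ k\sum_{|B|=k}|w(B)|\le(6e)^{k-1}\sum_{u\in\lambda}s(u)^{k-1},
\qquad
\sum_{|B|=k,\ B\ni u_0}|w(B)|\le\big(6e\,s(\lambda)\big)^{k-1}.\]
\end{lemma}

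\begin{proof}
For a tree $\tau$ on $\{1,\dots,k\}$ and a map $\phi:\{1,\dots,k\}\to\lambda$, put $W_\tau(\phi)=\prod_{\{a,b\}\in\tau}W(\phi(a),\phi(b))$. We label the boxes of $B$, apply Lemma \ref{LemPenrose}, and drop the injectivity of $\phi$:
\[ \sum_{|B|=k}|w(B)|\le\frac1{k!}\sum_\tau\sum_\phi W_\tau(\phi),\qquad
\sum_{|B|=k,\ B\ni u_0}|w(B)|\le\frac1{(k-1)!}\sum_\tau\sum_{\phi(1)=u_0}W_\tau(\phi).\]
There are $k^{k-2}$ trees $\tau$, and $k^{k-1}/k!\le e^{k-1}$. In the second bound, we sum over the images of the leaves one after the other. The sum over $\phi$ is then at most $(\max_u\Delta(u))^{k-1}$, and \eqref{EqDegree} gives the second inequality.

By \eqref{EqDegree} again, the first inequality follows from
\begin{equation}\label{EqSid}
\sum_\phi W_\tau(\phi)\le\sum_u\Delta(u)^{k-1}.
\end{equation}
This is an inequality of Sidorenko \cite{Sidorenko}, whose proof we recall. It is an equality for $k=2$, so let $k\ge3$. We may discard the boxes with $\Delta(u)=0$. Orient $\tau$ away from the vertex $1$, and consider the measure
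\[ M(\phi)=\Delta(\phi(1))\prod_{a\to b}\frac{W(\phi(a),\phi(b))}{\Delta(\phi(a))}.\]
As $W$ is symmetric, the measure $\Delta$ is invariant under the Markov kernel $W(u,u')/\Delta(u)$. So the image of $M$ under each map $\phi\mapsto\phi(a)$ is $\Delta$.

Let $d_a$ be the degree of $a$ in $\tau$, so that $\sum_a(d_a-1)=k-2$. The inequality of arithmetic and geometric means gives
\[ W_\tau(\phi)=M(\phi)\prod_a\Delta(\phi(a))^{d_a-1}\le M(\phi)\sum_a\frac{d_a-1}{k-2}\,\Delta(\phi(a))^{k-2}.\]
Summing over $\phi$ proves \eqref{EqSid}.
\end{proof}

\subsection{Main result}\label{SubsectMain}
\begin{theorem}\label{ThMain}
For every $\alpha>0$, every diagram $\lambda$ and every reduced partition $\mu$,
\[ |\Ch_\mu(\lambda)|\le(6e)^{|\mu|-\ell(\mu)}\prod_{h=1}^{\ell(\mu)}\ \sum_{u\in\lambda}s(u)^{\mu_h-1}.\]
\end{theorem}

\begin{proof}
Take absolute values in Proposition \ref{PropExpansion} and forget that the sets are disjoint. This gives
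\[ |\Ch_\mu(\lambda)|\le z_\mu\prod_k\frac1{\ell_k!}\Big(\sum_{|B|=k}|w(B)|\Big)^{\ell_k}
=\prod_k\Big(k\sum_{|B|=k}|w(B)|\Big)^{\ell_k}.\]
We conclude with Lemma \ref{LemTrees}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmBound}]
Let $\mu$ be the reduced type of $\sigma$ and $K=|\mu|$. Then $1\le K\le n$, unless $\sigma$ is the identity, and $K\le2|\sigma|$. Moreover $(n)_K\ge(n!)^{K/n}\ge(n/e)^K$. By Theorem \ref{ThMain},
\[ |\chi_\lambda(\sigma)|\le(6e^3)^{|\sigma|}\prod_h\Big(n^{-\mu_h}\sum_{u\in\lambda}s(u)^{\mu_h-1}\Big),\]
and $6e^3<121$. The first bound follows from $s(u)\le s(\lambda)$. The second follows from $s(u)^{k-1}\le(\sqrt\alpha\,\lambda_i)^{k-1}+(\lambda'_j/\sqrt\alpha)^{k-1}$ for $u=(i,j)$.
\end{proof}

\begin{remark}
It is shown in \cite[Section 3.3]{DF13} that $\Ch_\mu$ has degree exactly $|\mu|+\ell(\mu)$ in the free cumulants. For balanced diagrams, Theorem \ref{ThMain} gives $|\Ch_\mu(\lambda)|\le C^{|\mu|}\sqrt n^{\,|\mu|+\ell(\mu)}$, where $C$ depends only on $A$. The degree thus governs the size of $\Ch_\mu$ for all $\mu$ simultaneously.
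\end{remark}

\section{Zeros}\label{SectZeros}

Let $f$ be a class function on $\Sy_n$ with $f(\mathrm{id})=1$. Its \emph{generating polynomial} is
\[ Z_f(y_2,y_3,\dots)=\sum_{\mu\text{ reduced}}\frac{(n)_{|\mu|}}{z_\mu}\,f(\mu)\,y_\mu .\]
In other words, we sum $f(\sigma)$ over $\Sy_n$, with a factor $y_k$ for each cycle of length $k\ge2$. We say that $f$ has \emph{rate} $t>0$ if
\[ Z_f(y)\ne0\quad\text{whenever }|y_k|<(nt)^{1-k}\text{ for all }k\ge2 .\]

\subsection{A zero-free polydisc}
The next lemma is the classical criterion of Gruber and Kunz \cite{GruberKunz}.

\begin{lemma}\label{LemPolymer}
Let $V$ be a finite set, and let $\zeta(B)$ be complex numbers indexed by the subsets $B\subseteq V$ with $|B|\ge2$. For $U\subseteq V$, let $\Xi(U)$ be the sum of $\prod_h\zeta(B_h)$ over all unordered families of disjoint such subsets of $U$. Assume that $\sum_{B\ni u}2^{|B|-1}|\zeta(B)|\le\frac12$ for all $u\in V$. Then $\Xi(U)\neq0$ for all $U$, and
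\[ \Big|\frac{\Xi(U)}{\Xi(U\setminus\{u\})}-1\Big|\le\frac12\qquad(u\in U).\]
\end{lemma}

\begin{proof}
We use induction on $|U|$, starting from $\Xi(\emptyset)=1$. One has
\[ \Xi(U)-\Xi(U\setminus\{u\})=\sum_{u\in B\subseteq U}\zeta(B)\,\Xi(U\setminus B).\]
By the induction hypothesis, $|\Xi(U\setminus B)|\le2^{|B|-1}|\Xi(U\setminus\{u\})|$. The claim follows.
\end{proof}

\begin{proposition}\label{PropRate}
Let $\lambda\vdash n$. On the polydisc $|y_k|\le(100\,s(\lambda))^{1-k}$, the polynomial $Z_{\chi_\lambda}$ does not vanish and $|\log Z_{\chi_\lambda}|\le n\log2$. In particular, $\chi_\lambda$ has rate $100\,s(\lambda)/n$.
\end{proposition}

\begin{proof}
By Proposition \ref{PropExpansion}, $Z_{\chi_\lambda}=\Xi(\lambda)$ for the weights $\zeta(B)=w(B)\,y_{|B|}$. By Lemma \ref{LemTrees},
\[ \sum_{B\ni u}2^{|B|-1}|\zeta(B)|\le\sum_{k\ge2}\Big(\frac{12e}{100}\Big)^{k-1}<\frac12 .\]
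So Lemma \ref{LemPolymer} writes $Z_{\chi_\lambda}$ as a product of $n$ ratios, each within $\frac12$ of $1$. The sum of their principal logarithms is the branch of $\log Z_{\chi_\lambda}$ which vanishes at $y=0$.
\end{proof}

Define the \emph{cumulants} $\kappa_\mu$ by $\log Z_{\chi_\lambda}=\sum_\mu\kappa_\mu(\lambda)\,y_\mu/z_\mu$. For instance, $\kappa_{(k)}=\Ch_{(k)}$ and $\kappa_{(k,l)}=\Ch_{(k,l)}-\Ch_{(k)}\Ch_{(l)}$. Cauchy's inequality gives the following bound.

\begin{corollary}
For every reduced partition $\mu$, one has $|\kappa_\mu(\lambda)|\le z_\mu\,n\,(100\,s(\lambda))^{|\mu|-\ell(\mu)}$.
\end{corollary}

Compared with Theorem \ref{ThMain}, a factor $n^{\ell(\mu)-1}$ is gained. For fixed $\mu$ and balanced $\lambda$, this is the approximate factorization property of \cite{SniadyFact}.

\subsection{Composition of polynomials}
We need a multivariate form of Szeg\H o's composition theorem. It is classical (see \cite{Hinkkanen} for the multi-affine case), and we include the argument.

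\begin{lemma}\label{LemSzego}
Let $P=\sum_{\mathbf j}a_{\mathbf j}y^{\mathbf j}$ and $Q=\sum_{\mathbf j}b_{\mathbf j}y^{\mathbf j}$ have degree at most $n$ in each of the variables $y_k$. Assume that they have no zeros in the polydiscs $\{|y_k|<R_k\}$ and $\{|y_k|<R'_k\}$, respectively. Then
\[ P\star Q=\sum_{\mathbf j}\frac{a_{\mathbf j}\,b_{\mathbf j}}{\prod_k\binom n{j_k}}\,y^{\mathbf j}\]
has no zeros in $\{|y_k|<R_kR'_k\}$.
\end{lemma}

\begin{proof}
We use the Grace--Walsh--Szeg\H o coincidence theorem \cite[Section 3.4]{RahmanSchmeisser}: if a symmetric multi-affine polynomial vanishes at $(x_1,\dots,x_n)\in D^n$, where $D$ is a disc, then it vanishes at $(x,\dots,x)$ for some $x\in D$. Replace each $y_k^j$ in $P$ and $Q$ by $e_j(x_{k,1},\dots,x_{k,n})/\binom nj$. We obtain multi-affine polynomials $\tilde P(x)$ and $\tilde Q(x')$ without zeros in the corresponding polydiscs.

Next we use Asano's contraction \cite{Asano}: if $a+bx+cx'+dxx'$ does not vanish for $|x|<R$ and $|x'|<R'$, then $a+dz$ does not vanish for $|z|<RR'$. Indeed, setting $x=R\xi$ and $x'=R'\xi$ gives a polynomial in $\xi$ without roots in the open unit disc, so that $a\ne0$ and $|d|RR'\le|a|$.

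Apply this contraction in $\tilde P(x)\tilde Q(x')$ to each pair $(x_{k,i},x'_{k,i})$ in turn. The result is the coefficientwise product of $\tilde P$ and $\tilde Q$. Setting all its variables of index $k$ equal to $y_k$ gives $P\star Q$.
\end{proof}

We will compose with two particular polynomials.

\begin{lemma}\label{LemTwo}
The polynomial $L(y)=\sum_{j=0}^n\binom nj(n)_j\,y^j$ has no zeros in $|y|\le\frac1{4n}$. The polynomial $E(x)=\sum_{j=0}^nx^j/j!$ has no zeros in $|x|\le\frac n4$.
\end{lemma}

\begin{proof}
The polynomial $L$ counts the matchings of the complete bipartite graph $K_{n,n}$ by size. So Lemma \ref{LemPolymer} applies as soon as $2n|y|\le\frac12$. For $|x|\le n/4$, since $e^{5/4}<4$,
\[ |e^x-E(x)|\le\frac43\,\frac{(n/4)^{n+1}}{(n+1)!}\le\frac13\Big(\frac e4\Big)^n<e^{-n/4}\le|e^x|.\qedhere\]
\end{proof}

\subsection{Products of characters}\label{SubsectProducts}
For $m\le n$, we view $\Sy_m$ as a subgroup of $\Sy_n$.

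\begin{proposition}\label{PropProduct}
Let $m\le n$. If $f$ has rate $t$ on $\Sy_n$ and $f'$ has rate $t'$ on $\Sy_m$, then the pointwise product $ff'$ has rate $128\,tt'$ on $\Sy_m$.
\end{proposition}

\begin{proof}
We use the variables $y_2,\dots,y_n$, and the operation $\star$ with degree bound $n$. Put $R_k=(nt)^{1-k}(mt')^{1-k}$. Since $z_\mu\prod_k\binom n{\ell_k}=\prod_kk^{\ell_k}(n)_{\ell_k}$, one has
\[ Z_f\star Z_{f'}=\sum_\mu\frac{(n)_{|\mu|}(m)_{|\mu|}}{z_\mu\prod_kk^{\ell_k}(n)_{\ell_k}}\,f(\mu)f'(\mu)\,y_\mu .\]
By Lemma \ref{LemSzego}, this has no zeros in $\{|y_k|<R_k\}$.

Replace $y_k$ by $ky_k$, and compose with $\prod_kL(y_k)$. These two operations multiply the coefficient of $y_\mu$ by $\prod_kk^{\ell_k}(n)_{\ell_k}$. By Lemmas \ref{LemSzego} and \ref{LemTwo}, the polynomial
\[ F(y)=\sum_\mu\frac{(n)_{|\mu|}(m)_{|\mu|}}{z_\mu}\,f(\mu)f'(\mu)\,y_\mu\]
has no zeros in $\{|y_k|<R_k/(4nk)\}$.

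It remains to remove the factor $(n)_{|\mu|}$. Fix $y$ in this open polydisc. The polynomial $x\mapsto F(x^2y_2,x^3y_3,\dots)$ has degree at most $n$, and has no zeros in $|x|<1+\eta$ for some $\eta>0$. Composing it with $E$ divides the coefficient of $x^K$ by $K!\binom nK=(n)_K$. Hence
\[ Z_{ff'}(x^2y_2,x^3y_3,\dots)\ne0\qquad\text{for }|x|<(1+\eta)\,n/4 .\]
Taking $x=n/4$, we see that $Z_{ff'}$ has no zeros in the open polydisc of radii
\[ \Big(\frac n4\Big)^k\frac{R_k}{4nk}=\frac{(m\,tt')^{1-k}}{4^{k+1}k}.\]
Finally, $4^{k+1}k\le128^{k-1}$ for $k\ge2$.
\end{proof}

From now on, $C_0=12800$.

\begin{theorem}\label{ThmZeros}
Let $\alpha>0$, and let $\lambda^1,\dots,\lambda^r$ be diagrams of sizes $n_1,\dots,n_r\ge1$. Put
\[ m=\min_in_i,\qquad\varepsilon=m\prod_{i=1}^r\frac{C_0\,s(\lambda^i)}{n_i},\qquad
\Phi(x)=\sum_{\sigma\in\Sy_m}x^{|\sigma|}\prod_{i=1}^r\chi_{\lambda^i}(\sigma).\]
Write $\log\Phi(x)=\sum_{j\ge1}c_jx^j$ near $0$. If $x$ is real and $|x|\varepsilon\le1$, then $\Phi(x)>0$, and for every $d\ge0$,
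\[ \Big|\log\Phi(x)-\sum_{j=1}^dc_jx^j\Big|\le m\,(|x|\varepsilon)^{d+1}.\]
\end{theorem}

\begin{proof}
Start from a diagram of size $m$, and multiply by the other characters one at a time. By Propositions \ref{PropRate} and \ref{PropProduct}, the function $f=\prod_i\chi_{\lambda^i}$ has rate $\varepsilon/(128\,m)$ on $\Sy_m$. As $\Phi(x)=Z_f(x,x^2,x^3,\dots)$, all roots $\xi$ of $\Phi$ satisfy $|\xi|\ge128/\varepsilon$.

The polynomial $\Phi$ is real, has degree less than $m$, and $\Phi(0)=1$. So it is positive on $[-1/\varepsilon,1/\varepsilon]$, and $\Phi(x)=\prod_\xi(1-x/\xi)$. This gives $|c_j|\le m(\varepsilon/128)^j$, and we sum over $j>d$.
\end{proof}

The last step, from a zero-free disc to a Taylor approximation, is the one used in Barvinok's interpolation method \cite{Barvinok}.

\section{Application: products and restrictions for large Young diagrams}\label{SectAppl}

\subsection{Kronecker coefficients}
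\begin{proof}[Proof of Theorem \ref{ThmKron}]
Take $\alpha=1$ and $c=C_0^{-4}$. For diagrams $\lambda^1,\dots,\lambda^r$ of size $n$, the multiplicity of the trivial representation in $V^{\lambda^1}\otimes\dots\otimes V^{\lambda^r}$ is
\[ \frac{f^{\lambda^1}\cdots f^{\lambda^r}}{n!}\,\Phi(1).\]
For $r=3$, this is $g(\lambda^1,\lambda^2,\lambda^3)$, and $\varepsilon=C_0^3s_1s_2s_3/n^2\le1$. Theorem \ref{ThmZeros} with $d=0$ gives $\Phi(1)>0$ and $|\log\Phi(1)|\le C_0^3s_1s_2s_3/n$.

For the last assertion, add an arbitrary fourth diagram $\lambda^4\vdash n$. As $s(\lambda^4)\le n$, we have $\varepsilon\le C_0^4s_1s_2s_3/n^2\le1$, so that $\Phi(1)>0$ again.
\end{proof}

\begin{remark}\label{RmkOptimal}
It is classical that $g(\lambda^1,\lambda^2,\lambda^3)=0$ when $\ell(\lambda^1)>\ell(\lambda^2)\ell(\lambda^3)$. Let $\lambda^2=\lambda^3$ be the rectangle with $k$ rows of length $k^2+1$, and let $\lambda^1$ be its conjugate. Then $g=0$, while $s_1s_2s_3=(1+k^{-2})\,n^2$. So the hypothesis of Theorem \ref{ThmKron} is optimal up to the constant.
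\end{remark}

There is an analogue of these coefficients for each $\alpha$. Put $\omega_\lambda(\sigma)=\alpha^{-|\sigma|/2}\chi_\lambda(\sigma)$, and define numbers $q$ by
\[ \omega_{\lambda^1}\,\omega_{\lambda^2}=\sum_{\lambda^3\vdash n}q(\lambda^1,\lambda^2;\lambda^3)\,\omega_{\lambda^3}.\]
They sum to $1$ over $\lambda^3$. For $\alpha=1$, one has $q=g\,f^{\lambda^3}/(f^{\lambda^1}f^{\lambda^2})$. For $\alpha=2$, the $\omega_\lambda$ are the spherical functions of $\Sy_{2n}$ with respect to the hyperoctahedral group \cite[VII.2]{Macdonald}. For a general $\alpha$, no representation is available to explain the sign of $q$. However, \eqref{EqOrth} gives
\begin{equation}\label{EqKrein}
q(\lambda^1,\lambda^2;\lambda^3)=\PP_n(\lambda^3)\,\Phi(\alpha^{-1/2}),
\end{equation}
so that Theorem \ref{ThmZeros} has the following consequence.

\begin{corollary}
If $C_0^3\,s(\lambda^1)s(\lambda^2)s(\lambda^3)\le\sqrt\alpha\,n^2$, then $q(\lambda^1,\lambda^2;\lambda^3)>0$.
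\end{corollary}

\subsection{An asymptotic formula for balanced diagrams}
For three diagrams of size $n$, set
\[ u_i=n^{-3/2}\Ch_{(2)}(\lambda^i),\qquad v_i=n^{-2}\Ch_{(3)}(\lambda^i),\qquad U=u_1u_2u_3,\]
\[ H=\frac{v_1v_2v_3}3+U^2-\frac{(2v_1+1)u_2^2u_3^2+(2v_2+1)u_1^2u_3^2+(2v_3+1)u_1^2u_2^2}4 .\]

\begin{theorem}\label{ThmEquiv}
Fix $\alpha>0$ and $A\ge1$. Uniformly over all $\lambda^1,\lambda^2,\lambda^3\vdash n$ with $s(\lambda^i)\le A\sqrt n$, as $n\to\infty$,
\[ q(\lambda^1,\lambda^2;\lambda^3)=\PP_n(\lambda^3)\exp\Big(\frac{\sqrt n\,U}{2\sqrt\alpha}+\frac H\alpha+O(n^{-1/2})\Big).\]
In particular, for $\alpha=1$,
\[ g(\lambda^1,\lambda^2,\lambda^3)=\frac{f^{\lambda^1}f^{\lambda^2}f^{\lambda^3}}{n!}\exp\Big(\frac{\sqrt n\,U}2+H+O(n^{-1/2})\Big).\]
\end{theorem}

\begin{proof}
Here $\varepsilon=O(n^{-1/2})$. By \eqref{EqKrein} and Theorem \ref{ThmZeros} with $d=2$, it is enough to show that $c_1=\frac12\sqrt n\,U$ and $c_2=H$, up to errors $O(n^{-1/2})$. Note that $u_i$ and $v_i$ are bounded, by Theorem \ref{ThMain}.

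Write $\Phi(x)=1+a_1x+a_2x^2+\cdots$, so that $c_1=a_1$ and $c_2=a_2-a_1^2/2$. Transpositions give
\[ a_1=\frac{n^{9/2}\,U}{2\,(n)_2^2}=\frac{\sqrt n\,U}2\Big(1-\frac1n\Big)^{-2},\qquad
\frac{a_1^2}2=\frac{nU^2}8+\frac{U^2}2+O(n^{-1}).\]
The permutations with $|\sigma|=2$ have reduced type $(3)$ or $(2,2)$. Hence
\[ a_2=\frac{n^6\,v_1v_2v_3}{3\,(n)_3^2}+\frac1{8\,(n)_4^2}\prod_{i=1}^3\Ch_{(2,2)}(\lambda^i).\]
The Kerov polynomials listed in \cite[Section 2.6]{DF13} yield, with $\gamma=(1-\alpha)/\sqrt\alpha$,
\[ \Ch_{(2,2)}=\Ch_{(2)}^2-4\Ch_{(3)}+2\gamma\Ch_{(2)}-2n(n-1).\]
So $\Ch_{(2,2)}(\lambda^i)=n^3\big(u_i^2-(4v_i+2)/n+O(n^{-3/2})\big)$. As $(n)_4^2=n^8(1-12/n+O(n^{-2}))$, we get
\[ a_2=\frac{v_1v_2v_3}3+\frac{nU^2}8+\frac{3U^2}2-\frac18\sum_{i=1}^3(4v_i+2)\prod_{j\ne i}u_j^2+O(n^{-1/2}).\]
Subtracting $a_1^2/2$ gives $c_2=H+O(n^{-1/2})$.
\end{proof}

Let us give two examples with $\alpha=1$. In this case, Frobenius' formulas read
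\[ \Ch_{(2)}(\lambda)=2\sum_{(i,j)\in\lambda}(j-i),\qquad
\Ch_{(3)}(\lambda)=3\sum_{(i,j)\in\lambda}(j-i)^2-\frac32n(n-1).\]
So $u_i=0$ for a self-conjugate diagram, while $v_i$ tends to $-1$ for squares and to $-\frac12$ for staircases. For the square $\delta=(k^k)$ and the staircase $\rho=(k,k-1,\dots,1)$, we obtain
\[ g(\delta,\delta,\delta)\sim e^{-1/3}\,\frac{(f^{\delta})^3}{|\delta|!},\qquad
g(\rho,\rho,\rho)\sim e^{-1/24}\,\frac{(f^{\rho})^3}{|\rho|!}\qquad(k\to\infty).\]
By the hook formula, both coefficients are $\sqrt{n!}\,e^{-O(n)}$, as conjectured by Pak and Panova \cite{PakPanova}.

\subsection{Restrictions}
Let $\lambda\vdash n$ and $m\le n$. The restriction of $\chi_\lambda$ to $\Sy_m$ can be expanded as $\sum_{\nu\vdash m}p_\lambda(\nu)\chi_\nu$. The numbers $\binom nm p_\lambda(\nu)$ are the Jack binomial coefficients \cite{Lassalle08}. For $\alpha=1$, the branching rule gives $p_\lambda(\nu)=f^{\lambda/\nu}f^\nu/f^\lambda$, where $f^{\lambda/\nu}$ is the number of standard tableaux of shape $\lambda/\nu$.

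\begin{corollary}
If $\nu\vdash m$ and $C_0^2\,s(\lambda)s(\nu)\le n$, then $p_\lambda(\nu)>0$ and
\[ \Big|\log\frac{p_\lambda(\nu)}{\PP_m(\nu)}\Big|\le C_0^2\,\frac{m\,s(\lambda)s(\nu)}n .\]
\end{corollary}

\begin{proof}
By \eqref{EqOrth}, $p_\lambda(\nu)=\PP_m(\nu)\Phi(1)$ for the pair $(\lambda,\nu)$. Apply Theorem \ref{ThmZeros} with $d=0$ and $\varepsilon=C_0^2s(\lambda)s(\nu)/n$.
\end{proof}

For $\alpha=1$ and balanced $\lambda$ and $\nu$ with $m\le n/(C_0A)^4$, this reads
\[ f^{\lambda/\nu}=\frac{f^\lambda f^\nu}{m!}\exp\big(O(m^{3/2}n^{-1/2})\big).\]
Dousse and F\'eray \cite{DousseFeray} proved the upper bound for $m=O(\sqrt n)$, and conjectured a two-sided estimate of this form.

\end{document}
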